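\documentclass[11pt]{article}
\usepackage{amssymb, amsthm, amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{NN}[thm]{}
\numberwithin{equation}{section}

\renewcommand{\phi}{\varphi}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\af}{\alpha}
\newcommand{\ep}{\epsilon}
\newcommand{\dt}{\delta}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\CA}{$C^*$-algebra}

\title{MF-embedding of reduced $C^*$-algebras of extensions of free groups by amenable groups and by free groups}
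\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\Gamma$ be a countable group and let $N$ be a normal subgroup which is free, of finite or infinite rank. We show that $C^*_r(\Gamma)$ is an MF-algebra whenever $\Gamma/N$ is amenable. The extreme cases $N=\Gamma$ and $N=\{1\}$ are theorems of Haagerup and Thorbj\o rnsen and of Tikuisis, White and Winter. We also show that $C^*_r(\Gamma)$ is MF whenever $\Gamma/N$ is free. No assumption is made on the action of $\Gamma$ on $N.$

Consequently, the reduced \CA\ is MF for every extension of a surface group by an amenable group, for $Aut(\F_2)$ and for the braid group on four strands. For each non-amenable group among all of these, the semigroup $Ext(C^*_r(\Gamma))$ is not a group.
\end{abstract}

\section{Introduction}

MF-algebras were introduced by Blackadar and Kirchberg (\cite{BK}). They are the separable \CA s which embed into $\prod_n M_{k_n}/\bigoplus_n M_{k_n}.$ Deciding for which groups $\Gamma$ the algebra $C^*_r(\Gamma)$ is MF is a long-standing problem (see \cite{Ma} for a survey). It has two basic positive answers, with unrelated proofs. Haagerup and Thorbj\o rnsen (\cite{HT}) settled free groups by means of random matrices. Tikuisis, White and Winter (\cite{TWW}) settled amenable groups by means of classification theory.

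Several further classes are known. Hadwin and Shen (\cite{HS}) treated crossed products by $\Z$ under a recurrence assumption on the automorphism. Rainone and Schafhauser (\cite{RS}) treated groups with an \emph{amenable normal subgroup} and a free quotient. Limit groups are due to Louder and Magee (\cite{LM}). Groups which virtually embed into right-angled Artin groups, among them the hyperbolic free-by-cyclic groups, are due to Magee and Thomas (\cite{MT}). Results on amalgamated free products and graph products can be found in \cite{Sc2} and \cite{GKMP}.

We consider the problem whether the MF property passes from a \emph{free normal subgroup} to an extension by an amenable group. For soficity, permanence under amenable extensions is a well-known theorem (\cite{ES}). That proof discards the boundary of a F\o lner set, which is not allowed in operator norm. We prove that $C^*_r(\Gamma)$ is MF for every extension $\Gamma$ of a free group by an amenable group (\ref{Tam}), and also for every extension of a free group by a free group (\ref{Tfree}). As far as we know, both statements were open. It follows, for instance, that the class of groups with MF reduced \CA\ is closed under extensions with kernel $\F_2$ (\ref{Cout}). Examples are listed in \ref{Cex}.

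The plan of the proof is taken from Lin's asymptotic embedding of crossed products (\cite{Ln}, Lemma 7.1 and Corollary 7.4). Lin starts with an embedding $\phi$ of an amenable \CA\ $A$ whose invariant is fixed by an automorphism $\af.$ He forms the sum of the translates $\phi,\phi\circ\af,\dots,\phi\circ\af^n$ and repairs the failure of covariance at the two ends by a stable uniqueness theorem. There is no obstruction, because the target has trivial $K_1$ and divisible $K_0.$

For $A=C^*_r(N)$ this plan meets two difficulties. First, embeddings of $A$ into matrix ultraproducts are not determined by $K$-theory and traces. We use concentration of measure and Hall's theorem to construct one whose \emph{unitary equivalence class} is fixed by any prescribed countable set of automorphisms (\ref{Tinv}). Second, such an embedding is not nuclear, so it need not absorb the auxiliary summand in a stable uniqueness theorem. We use $K$-amenability to choose a summand which it does absorb (\ref{Thom}).

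\section{Preliminaries}

\begin{NN}\label{Nnot}
All groups are countable and discrete. Denote by $\lambda_G$ the left regular representation of $G$ and by $\tau_G$ the canonical trace of $C^*_r(G).$ A homomorphism from $G$ to the unitary group of a \CA\ is \emph{tempered} if it extends to $C^*_r(G).$ Representations induced from tempered ones are tempered. Since $\tau_G$ is faithful, a homomorphism $\psi$ on $C^*_r(G)$ is injective as soon as $f\circ\psi=\tau_G$ for some state $f.$

Fix a free ultrafilter $\omega$ on $\N$ and write $\prod_\omega B_j$ for the norm ultraproduct of \CA s $B_j.$ We will use the usual diagonal argument. Consider countably many $*$-polynomial equations with coefficients in $\prod_\omega B_j,$ each unknown being confined to a fixed ball. If every finite subsystem has arbitrarily good approximate solutions, then the whole system has an exact solution.

Let $\cU$ be the universal UHF-algebra, let $\cQ=\prod_\omega\cU$ and let $\tau$ be the limit trace on $\cQ.$ If $B=\prod_\omega M_{k_j}(\cQ),$ then
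\begin{equation}\label{eK}
K_1(B)=0,\quad K_0(B)\ \text{is divisible},\quad B\ \text{has cancellation of projections}.
\end{equation}
Indeed, matrix algebras over $\cU$ have cancellation, their unitaries are products of two exponentials $e^{ih}$ with $\|h\|\le\pi,$ and their projections split into any number of equivalent pieces. These three properties pass to ultraproducts.
\end{NN}

\begin{NN}\label{NMF}
A separable \CA\ is MF if and only if, for every finite tuple in it, the norms of finitely many $*$-polynomials in the tuple can be approximated by those of a tuple of matrices (see \cite{BK}). Hence the class of \CA s all of whose separable subalgebras are MF is closed under matrix amplifications, closures of increasing unions and ultraproducts. In particular it contains $\cQ$ and $\prod_\omega(\cK\otimes\cQ),$ where $\cK$ denotes the compact operators.

If $A$ and $B$ are MF and one of them is exact, then $A\otimes_{\min}B$ is MF (\cite{RS}, Proposition 3.6). If $G_0$ has index $k<\infty$ in $G,$ then $C^*_r(G)\subset M_k(C^*_r(G_0)).$ So $C^*_r(G)$ is MF if $C^*_r(G_0)$ is.
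\end{NN}

\begin{df}\label{Dwc}
Let $D$ be a unital \CA. A \emph{$G$-module over $D$} is a countably generated Hilbert $D$-module $E$ together with a unitary representation of $G$ in $\cL(E).$ We write $E\prec E'$ if, for any $\xi_1,\dots,\xi_r\in E,$ any finite subset $K\subset G$ and any $\ep>0,$ there are $m\ge1$ and $\eta_1,\dots,\eta_r\in (E')^m$ such that
$$
\|\la\xi_a,g\xi_b\ra-\la\eta_a,g\eta_b\ra\|<\ep\quad\text{for all } g\in K,\ 1\le a,b\le r.
$$
It is enough to check this for vectors in a subset with dense $D$-linear span. For $D=\C$ this is ordinary weak containment.

The relation is transitive. For fixed $E',$ the class of $E$ with $E\prec E'$ is closed under submodules and countable direct sums. If $E\prec E'$ and $\sigma\prec\sigma'$ are representations on separable Hilbert spaces, then $E\otimes\sigma\prec E'\otimes\sigma',$ as one sees on elementary tensors.
\end{df}

\begin{NN}\label{Ncyc}
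An \emph{odd cycle} for $G$ over $D$ is a triple $x=(E,\pi,X),$ where $(E,\pi)$ is a $G$-module over $D$ and $X=X^*\in\cL(E),$ such that $X^2-1$ and all $[X,\pi(g)]$ are compact. It is \emph{degenerate} if these operators vanish. \emph{Even cycles} are defined in the same way, with $E$ graded, $\pi$ even and $X$ odd.

Write $x\sim x'$ if, after identifying the two $G$-modules by a unitary, the operators are joined by a norm continuous path of operators of cycles. Odd and even cycles define classes in $KK^1(C^*(G),D)$ and $KK^0(C^*(G),D).$ One has
\begin{equation}\label{eoh}
[x]=[x']\iff x\oplus d\sim x'\oplus d'\ \text{ for some degenerate } d,\,d'
\end{equation}
(\cite{Bl}, 17.5 and 18.5.3; compress by the image of the identity to make all representations unital). Here $D$ need not be separable. Denote by ${\bf 1}$ the even cycle over $\C$ given by the trivial representation.
\end{NN}

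Free groups have the Haagerup property, and this property passes to extensions by amenable groups (\cite{CC}, Section 6.1). The work of Higson and Kasparov and of Tu therefore gives the following. Its second half is $K$-amenability in the sense of Cuntz (\cite{Cu}).

\begin{thm}[\cite{HK}, \cite{Tu}]\label{THK}
Let $\Gamma$ have a free normal subgroup with amenable quotient. Then $C^*(\Gamma)$ satisfies the Universal Coefficient Theorem. Moreover, there is an even cycle $\gamma$ for $\Gamma$ over $\C$ whose representation is tempered and for which $[\gamma]=[{\bf 1}].$
\end{thm}

\section{A stable homotopy theorem}

In this section $N$ is a free normal subgroup of $\Gamma,$ the quotient $\Gamma/N$ is amenable, and $D$ is a unital \CA.

\begin{df}\label{Dadm}
Let $\phi:N\to U(D)$ be a homomorphism. We say that $\phi$ \emph{absorbs finite representations} if, for every $\sigma:N\to U(m)$ with finite image, $\phi\otimes\sigma$ and $\phi\otimes1_m$ are unitarily equivalent in $M_m(D).$

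Denote by $D_\phi$ the Hilbert $D$-module $D$ with $N$ acting by left multiplication through $\phi.$ A $\Gamma$-module $E$ over $D$ is \emph{$\phi$-admissible} if $E\prec D_\phi$ as $N$-modules. A cycle is $\phi$-admissible if its module is.
\end{df}

\begin{lem}\label{Ladm}
Suppose that $\phi$ absorbs finite representations. Let $E$ be a $\Gamma$-module over $D$ and let $\sigma$ be a unitary representation of $\Gamma$ on a separable Hilbert space. If $E$ is $\phi$-admissible, or if $\sigma$ is tempered, then $E\otimes\sigma$ is $\phi$-admissible.
\end{lem}

\begin{proof}
We restrict everything to $N.$ By a theorem of Lubotzky and Shalom (\cite{LS}), every unitary representation of a finitely generated free group is weakly contained in a direct sum of representations with finite image. The same holds for $N,$ because every finite subset of $N$ lies in a finitely generated retract. Hence
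\begin{equation}\label{eabs}
D_\phi\otimes\rho\prec D_\phi
\end{equation}
for every unitary representation $\rho$ of $N$ on a separable Hilbert space. This proves the first case.

Now let $\sigma$ be tempered. Denote by $E_0$ and $D_0$ the modules $E$ and $D$ with the trivial action of $N.$ Kasparov's stabilization theorem gives $E_0\prec D_0.$ The unitary $\xi\otimes\dt_n\mapsto n^{-1}\xi\otimes\dt_n$ shows that $E\otimes\lambda_N\cong E_0\otimes\lambda_N,$ and likewise for $D_\phi.$ Thus, by (\ref{eabs}),
$$
E\otimes\sigma\prec E\otimes\lambda_N\cong E_0\otimes\lambda_N\prec D_0\otimes\lambda_N\cong D_\phi\otimes\lambda_N\prec D_\phi.\qedhere
$$
\end{proof}

The next lemma is the external Kasparov product. We include the argument because we need to know the module on which each homotopy takes place.

\begin{lem}\label{Lprod}
To an odd cycle $x=(E,\pi,X)$ over $D$ and an even cycle $y=(V,\sigma,Y)$ over $\C$ one can associate an odd cycle $x\cdot y$ on $(E\otimes V,\pi\otimes\sigma)$ with the following properties.

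{\rm (1)} If $x\sim x'$ and $y\sim y',$ then $x\cdot y\sim x'\cdot y'.$

{\rm (2)} Up to $\sim,$ the product is additive in each variable, and $x\cdot{\bf 1}\sim x.$

{\rm (3)} If $x$ or $y$ is degenerate, then $x\cdot y\sim d$ for a degenerate cycle $d.$
\end{lem}

\begin{proof}
Let $\theta$ be the grading operator of $V.$ Put $X_1=X\otimes\theta,$ $X_2=1\otimes Y$ and $J=\cK(E\otimes V).$ Note that $X_1X_2=-X_2X_1.$ Kasparov's technical theorem (\cite{Bl}, 14.6.2) provides $M\in\cL(E\otimes V)$ with $0\le M\le1$ such that
\begin{enumerate}
\item[(a)] $M(\cK(E)\otimes1)\subset J,$
\item[(b)] $(1-M)(1\otimes\cK(V))\subset J,$
\item[(c)] $M$ commutes modulo $J$ with $X_1,$ $X_2$ and all $\pi(g)\otimes\sigma(g).$
\end{enumerate}
(Apply it to the algebras $\cK(E)\otimes C^*(\sigma(\Gamma),\theta,Y,\cK(V))$ and $1\otimes\cK(V).$) The self-adjoint part of
$$
M^{1/2}X_1+(1-M)^{1/2}X_2
$$
is the operator of a cycle, which we take as $x\cdot y.$

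The operators satisfying (a)--(c) form a convex set, so the choice of $M$ is irrelevant up to $\sim.$ The technical theorem also allows one $M$ to be chosen for all members of given continuous paths of operators $X$ and $Y.$ This gives (1). For (2), use a direct sum of two choices of $M,$ and use $M=1$ when $y={\bf 1}.$

If $y$ is degenerate, (b) is not needed to obtain a cycle. Contracting $M$ linearly to $0$ then leads to the degenerate operator $X_2.$ If $x$ is degenerate, (a) is not needed, and moving $M$ linearly to $1$ leads to the degenerate operator $X_1.$
\end{proof}

\begin{thm}\label{Thom}
Suppose that $\phi:N\to U(D)$ absorbs finite representations. Let $x$ be a $\phi$-admissible odd cycle for $\Gamma$ over $D$ with $[x]=0.$ Then there are degenerate cycles $d$ and $d'$ such that $d$ is $\phi$-admissible and $x\oplus d\sim d'.$
\end{thm}

\begin{proof}
Let $\gamma$ be as in \ref{THK}. By (\ref{eoh}), there are degenerate odd cycles $d_1,d_2$ over $D$ and degenerate even cycles $e_1,e_2$ over $\C$ such that
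$$
x\oplus d_1\sim d_2\quad\text{and}\quad{\bf 1}\oplus e_1\sim\gamma\oplus e_2.
$$
Multiply the second relation by $x$ and the first by $\gamma.$ By \ref{Lprod},
$$
x\oplus(x\cdot e_1)\oplus(d_1\cdot\gamma)\sim(x\cdot\gamma)\oplus(x\cdot e_2)\oplus(d_1\cdot\gamma)\sim(d_2\cdot\gamma)\oplus(x\cdot e_2).
$$
By part (3) of \ref{Lprod}, each of $x\cdot e_i$ and $d_i\cdot\gamma$ may be replaced by a degenerate cycle on the same module. The modules of $x\cdot e_1$ and $d_1\cdot\gamma$ are $\phi$-admissible by the two cases of \ref{Ladm}.
\end{proof}

\begin{rem}
Multiplying by $\gamma$ to improve the representations in a cycle is a device from \cite{Cu} and \cite{Sk}. Kasparov theory relative to a class of modules closed under weak containment is developed in general in \cite{Sz}.
\end{rem}

\section{Free groups}

\begin{NN}\label{Nhaar}
Let $\F_m$ be free on $a_1,\dots,a_m.$ Identify $\cX_d={\rm Hom}(\F_m,U(d))$ with $U(d)^m.$ Give it the Haar probability measure $\mu$ and the metric $\dist(x,y)=\max_i\|x(a_i)-y(a_i)\|.$ We use three facts.

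(i) For $\af\in Aut(\F_m),$ the map $T_\af(x)=x\circ\af$ preserves $\mu,$ since this is so for Nielsen transformations. It is Lipschitz, with a constant independent of $d.$

(ii) Given $\dt,\kappa>0,$ for all large $d$ the $\dt$-neighborhood of any Borel subset of $\cX_d$ of measure at least $\kappa$ has measure greater than $3/4.$ This is concentration of measure (\cite{GM}; \cite{MM}, Corollary 17). It holds for the Hilbert--Schmidt metric, which dominates ours.

(iii) For every $z\in M_k\otimes\C[\F_m],$ one has $\|({\rm id}\otimes x)(z)\|\to\|({\rm id}\otimes\lambda_{\F_m})(z)\|$ in probability as $d\to\infty.$ This is the theorem of Collins and Male (\cite{CM}).
\end{NN}

\begin{lem}\label{Lhall}
Let $\Phi\subset Aut(\F_m)$ be a finite subset and let $\ep>0.$ For all large $d$ the following holds. If $\cG\subset\cX_d$ is a Borel set with $\mu(\cG)\ge15/16,$ then there are a non-empty finite set $S,$ points $x_s\in\cG$ $(s\in S)$ and permutations $\pi_\af$ of $S$ $(\af\in\Phi)$ such that
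$$
\dist(x_s\circ\af,\ x_{\pi_\af(s)})<\ep\quad\text{for all } s\in S,\ \af\in\Phi.
$$
\end{lem}

\begin{proof}
We may assume that $\Phi$ is non-empty and closed under inverses. Let $C\ge1$ be a Lipschitz constant for all $T_\af,$ $\af\in\Phi.$ Put $\dt=\ep/4C^2$ and $\kappa=1/16|\Phi|,$ and let $d$ be so large that (ii) of \ref{Nhaar} applies.

Partition $\cX_d$ into finitely many Borel sets of diameter at most $\dt,$ called cells. For cells $p$ and $q,$ write $p\to_\af q$ if
$$
\dist(T_\af p,q)\le\dt\quad\text{or}\quad\dist(p,T_\af^{-1}q)\le\dt.
$$
Then $p\to_\af q$ if and only if $q\to_{\af^{-1}}p.$ In that case $\dist(T_\af x,y)\le3C^2\dt<\ep$ for all $x\in p$ and $y\in q.$ For a union $U$ of cells, let $R_\af U$ be the union of all $q$ with $p\to_\af q$ for some cell $p\subset U.$ It contains the $\dt$-neighborhood of $T_\af U.$ Therefore
\begin{equation}\label{econc}
\mu(U)\ge\kappa\ \Longrightarrow\ \mu(R_\af U)>3/4.
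\end{equation}

Start with the union $Y$ of the cells which meet $\cG.$ As long as there are $\af\in\Phi$ and a union of cells $U\subset Y$ with
\begin{equation}\label{edel}
\mu(U)\le1/2\quad\text{and}\quad\mu(Y\cap R_\af U)<\mu(U),
\end{equation}
delete $U$ from $Y$ and charge it to $\af.$ Let $Z_\af$ be the union of the sets charged to $\af$ so far. We claim that $\mu(Z_\af)<\kappa$ for all $\af$ at all times.

Suppose that this holds before a deletion, and let $Y$ denote the set at that moment. Then $\mu(\cX_d\setminus Y)\le1/16+|\Phi|\kappa=1/8.$ The set $U$ to be deleted has $\mu(R_\af U)<1/8+1/2,$ so $\mu(U)<\kappa$ by (\ref{econc}). Hence the new set $Z_\af$ has measure less than $2\kappa\le1/8.$ Apply (\ref{edel}) to each of the disjoint sets composing $Z_\af,$ and note that $Y$ has only decreased in the meantime. This gives $\mu(Y\cap R_\af Z_\af)\le\mu(Z_\af).$ So $\mu(R_\af Z_\af)\le1/4,$ and (\ref{econc}) proves the claim.

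The process stops at a set $Y$ with $\mu(Y)\ge7/8.$ For this set,
\begin{equation}\label{ehall}
\mu(Y\cap R_\af U)\ge\mu(U)\quad\text{for all }\af\in\Phi\text{ and all unions of cells }U\subset Y.
\end{equation}
For $\mu(U)\le1/2$ this is the stopping condition. If $\mu(U)>1/2,$ then $U'=Y\setminus R_\af U$ has measure less than $1/4,$ and $R_{\af^{-1}}U'$ is disjoint from $U.$ Thus $\mu(U')\le\mu(Y\cap R_{\af^{-1}}U')\le\mu(Y)-\mu(U),$ which is (\ref{ehall}).

Consider the homogeneous linear system
$$
\sum_q c_\af(p,q)=w(p),\qquad\sum_p c_\af(p,q)=w(q)\qquad(\af\in\Phi),
$$
where $p,q$ run over the cells of $Y$ and $c_\af(p,q)=0$ unless $p\to_\af q.$ By (\ref{ehall}) and the weighted form of Hall's theorem, it has a non-negative solution with $w(p)=\mu(p).$ Its coefficients are integers, so it also has a non-zero solution in non-negative integers.

Fix such a solution. For each cell $p$ of $Y,$ take $w(p)$ indices $s,$ all labelled by one point $x_s\in p\cap\cG.$ Let $S$ be the set of all these indices. Let $\pi_\af$ send exactly $c_\af(p,q)$ of the indices belonging to $p$ to indices belonging to $q.$
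\end{proof}

\begin{thm}\label{Tinv}
Let $N$ be a free group and let $\af_1,\af_2,\dots\in Aut(N).$ Then there is a homomorphism $\phi:N\to U(\cQ)$ such that

{\rm (1)} $\phi$ is tempered and $\tau\circ\phi=\tau_N;$

{\rm (2)} $\phi\circ\af_i$ is unitarily equivalent to $\phi$ in $\cQ$ for every $i;$

{\rm (3)} $\phi$ absorbs finite representations.
\end{thm}

\begin{proof}
We may assume that $N\neq\{1\}.$ Let $a_1,a_2,\dots$ be a finite or infinite basis of $N,$ and let $N_m$ be generated by the $a_l$ with $l\le m.$ Enumerate the group ring of $N$ over $\Q+\Q\sqrt{-1}$ as $z_1,z_2,\dots.$

Fix $j.$ Choose $m\ge j$ such that $N_m$ contains $\af_i(N_j)$ and the support of $z_i$ for all $i\le j.$ The group $\af_i(N_j)$ is a free factor of $N,$ and hence of $N_m$ by the Kurosh subgroup theorem. So there is $\af_i'\in Aut(N_m)$ which agrees with $\af_i$ on $N_j.$

The intersection of the kernels of all homomorphisms from $N_m$ to groups of order at most $j$ is a characteristic subgroup of finite index. Let $\Lambda$ be the regular representation of the quotient, viewed as a representation of $N_m.$ Then
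\begin{equation}\label{eLam}
\Lambda\circ\af_i'\cong\Lambda,\qquad\text{and}\qquad\Lambda\otimes\sigma\cong\Lambda\otimes1\ \text{ whenever }|\sigma(N_m)|\le j.
\end{equation}
Put
$$
\cG=\{x\in{\rm Hom}(N_m,U(d)):\ \|(\Lambda\otimes x)(z_i)\|\le\|\lambda_N(z_i)\|+1/j\ \text{ for } i\le j\}.
$$
Since $\Lambda\otimes\lambda_{N_m}$ is a multiple of $\lambda_{N_m},$ (iii) of \ref{Nhaar} shows that $\mu(\cG)\to1$ as $d\to\infty.$ For large $d,$ apply \ref{Lhall} with $\Phi=\{\af_1',\dots,\af_j'\}$ and $\ep=1/j,$ and define
$$
\rho_j=\Lambda\otimes\bigoplus_{s\in S}x_s.
$$
Extend $\rho_j$ to $N$ by sending $a_l$ to $1$ for $l>m,$ and embed the matrix algebra in which it takes values unitally into $\cU.$ By \ref{Lhall} and (\ref{eLam}), there are unitaries $u_{i,j}\in\cU$ with
\begin{equation}\label{einv}
\|u_{i,j}\rho_j(a_l)u_{i,j}^*-\rho_j(\af_i(a_l))\|<1/j\quad\text{for all } i,l\le j.
\end{equation}

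Let $\phi=(\rho_j)_j.$ It is tempered by the definition of $\cG.$ If $n\ne1,$ then $\Lambda(n)$ has trace zero for all large $j,$ because $N$ is residually finite. This proves (1). Part (2) follows from (\ref{einv}), and (3) follows from the second half of (\ref{eLam}).
\end{proof}

\begin{rem}
The deletion procedure in \ref{Lhall} is modelled on the familiar pruning of an expander graph after the removal of a few vertices. A single Haar distributed representation would not suffice in \ref{Tinv}. Its distribution is invariant under $Aut(\F_m),$ but in general its unitary equivalence class is not.
\end{rem}

\section{Extensions of free groups by amenable groups}

\begin{NN}\label{Nset}
Until \ref{Tam}, $N$ is a free normal subgroup of $\Gamma$ and $H=\Gamma/N$ is infinite and amenable. Write $\bar g$ for the image of $g$ in $H,$ and choose a lift $t_h\in\Gamma$ of each $h\in H.$

Apply \ref{Tinv} to the automorphisms of $N$ given by conjugation in $\Gamma.$ We obtain $\phi:N\to U(\cQ)$ and unitaries $u_h\in\cQ$ with $u_h\phi(n)u_h^*=\phi(t_hnt_h^{-1}).$ On the Hilbert $\cQ$-module $\ell^2(H)\otimes\cQ$ define
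$$
\Pi(g)(\dt_h\otimes b)=\dt_{\bar gh}\otimes u_{\bar gh}\,\phi(t_{\bar gh}^{-1}gt_h)\,u_h^*\,b.
$$
This is the representation induced from $\phi,$ conjugated by ${\rm diag}(u_h).$ So $\Pi$ is tempered, and
\begin{equation}\label{ePi}
\Pi(n)=1\otimes\phi(n)\quad\text{for all } n\in N.
\end{equation}

Put
$$
L=\prod\nolimits_\omega\cL(\ell^2(H)\otimes\cQ)\quad\text{and}\quad L_0=\prod\nolimits_\omega\cK(\ell^2(H)\otimes\cQ).
$$
Then $L_0$ is an ideal of $L,$ and we regard $\Pi$ as a homomorphism $C^*_r(\Gamma)\to L.$ A sequence $S=(S_j)$ of finite subsets of $H$ defines a diagonal projection $P_S\in L_0,$ and $\Pi(g)P_S\Pi(g)^*=P_{\bar gS}.$

Let $(F_j)$ be a left F\o lner sequence in $H.$ Choose finite symmetric sets $B_k\ni1$ with $B_kB_k\subset B_{k+1}$ and $\bigcup_kB_k=H.$ Set
$$
T_j^k=\{h\in H:\ B_kh\ \text{meets both } F_j\text{ and } H\setminus F_j\}.
$$
For fixed $k,$ we have $|T_j^k|/|F_j|\to0.$ If $k(j)\to\infty$ slowly enough, then $T_j=T_j^{k(j)}\cup\{1\}$ satisfies
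\begin{equation}\label{enull}
|T_j|/|F_j|\to0.
\end{equation}
Let $P,$ $p$ and $p_k$ be the projections defined by $(F_j),$ $(T_j)$ and $(T^k_j)_j.$ Then $p_1\le p_2\le\cdots\le p,$ and
\begin{equation}\label{ebd}
\Pi(g)p_k\Pi(g)^*\le p_{k+1},\qquad[P,\Pi(g)]\in p_kLp_k\qquad\text{whenever }\bar g\in B_k.
\end{equation}

Put $D=pLp.$ Both $D$ and $PLP$ satisfy (\ref{eK}). The homomorphism $\phi_D(n)=\Pi(n)p$ absorbs finite representations, by (\ref{ePi}) and \ref{Tinv}. In this section, \emph{admissible} means $\phi_D$-admissible.

We view $Lp$ as a Hilbert $D$-module with $\la\xi,\eta\ra=\xi^*\eta.$ For a closed submodule $E'\subset Lp,$ we identify $\cK(E')$ with the closed span of $\{\xi\eta^*:\xi,\eta\in E'\}$ in $L_0.$ By (\ref{ePi}),
\begin{equation}\label{ecopy}
P_SLp\cong(D_{\phi_D})^m\ \text{ as $N$-modules, if }|S_j|=m|T_j|\text{ for all large } j.
\end{equation}
Finally, let $E$ be the closure of $\bigcup_kp_kD.$ Then $\cK(E)$ is the closure of $\bigcup_kp_kLp_k.$
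\end{NN}

\begin{lem}\label{Lzero}
The triple $x=(E,\Pi,2P-1)$ is an admissible odd cycle for $\Gamma$ over $D,$ and $[x]=0$ in $KK^1(C^*(\Gamma),D).$
\end{lem}

\begin{proof}
The module $E$ is generated by the $p_k.$ By (\ref{ebd}), it is invariant under $\Pi(\Gamma)$ and $P,$ and $[P,\Pi(g)]\in\cK(E).$ As an $N$-module it is a submodule of $D_{\phi_D}.$ So $x$ is an admissible cycle.

We have $K_1(D)=0,$ and $K_0(D)$ is divisible. By \ref{THK} and the Universal Coefficient Theorem (\cite{Bl}, 23.1.1), it suffices to show that the induced map $K_1(C^*(\Gamma))\to K_0(D)$ is zero.

Put $I=P\cK(E)P.$ It is an ideal of $C=C^*(P\Pi(\Gamma)P,I)\subset PLP.$ The map $a\mapsto P\Pi(a)P+I$ is a unital homomorphism into $C/I,$ and the map in question is the composition
$$
K_1(C^*(\Gamma))\to K_1(C/I)\stackrel{\partial}{\to}K_0(I)\to K_0(D).
$$
By exactness, the range of $\partial$ has zero image in $K_0(C),$ and therefore in $K_0(PLP).$

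Now $I$ is the closure of the increasing union of the corners $(Pp_k)L(Pp_k).$ Suppose that two projections over such a corner have the same class in $K_0(PLP).$ By cancellation they are equivalent, and the partial isometry has its entries in the same corner. So $K_0(I)\to K_0(PLP)$ is injective. Hence $\partial=0.$
\end{proof}

\begin{lem}\label{Lemb}
Let $(E_1,\pi)$ be an admissible $\Gamma$-module over $D,$ and let $R=P$ or $R=1-P.$ Then there is a $D$-linear map $\iota:E_1\to R(1-p)Lp$ such that
$$
\iota(\xi)^*\iota(\eta)=\la\xi,\eta\ra\quad\text{and}\quad\Pi(g)\iota(\xi)=\iota(\pi(g)\xi)
$$
for all $\xi,\eta\in E_1$ and $g\in\Gamma.$
\end{lem}

\begin{proof}
Let $\xi_1,\xi_2,\dots$ generate $E_1.$ It suffices to find $y_1,y_2,\ldots\in R(1-p)Lp$ with
\begin{equation}\label{ecoef}
y_a^*\Pi(g)y_b=\la\xi_a,\pi(g)\xi_b\ra\quad\text{for all } a,\ b\text{ and } g\in\Gamma.
\end{equation}
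Indeed, $\xi_a\mapsto y_a$ then extends to a $D$-linear isometry $\iota$ with $\iota(\xi)^*\Pi(g)\iota(\eta)=\la\xi,\pi(g)\eta\ra.$ Expanding the inner product of $\Pi(g)\iota(\xi)-\iota(\pi(g)\xi)$ with itself shows that this element is zero.

By the diagonal argument of \ref{Nnot}, we need only solve (\ref{ecoef}) approximately, for $a,b\le r$ and for $g$ in a finite set $K\ni1.$ The equations with $g=1$ keep $\|y_a\|$ below $\|\xi_a\|+1.$

Let $\ep>0.$ Choose a non-empty finite set $\Omega\subset H$ with $|\Omega\cap\bar g^{-1}\Omega|\ge(1-\ep)|\Omega|$ for all $g\in K.$ For $a\le r,$ $g\in K$ and $h\in\Omega,$ put
$$
\zeta_{a,h}=\pi(t_h)^{-1}\xi_a\quad\text{and}\quad n(g,h)=t_{\bar gh}^{-1}gt_h\in N.
$$
Since $E_1$ is admissible, there are $m$ and $\eta_{a,h}\in(D_{\phi_D})^m$ such that
\begin{equation}\label{eapp}
\|\la\eta_{a,\bar gh},n(g,h)\eta_{b,h}\ra-\la\zeta_{a,\bar gh},\pi(n(g,h))\zeta_{b,h}\ra\|<\ep
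\end{equation}
whenever $a,b\le r,$ $g\in K$ and $h,\bar gh\in\Omega.$ The second inner product in (\ref{eapp}) equals $\la\xi_a,\pi(g)\xi_b\ra.$

Put $\Omega'=\bigcup_{g\in K}\bar g\Omega.$ For all large $j$ we choose $S_j\subset H$ such that
\begin{enumerate}
\item[(a)] $|S_j|=m|T_j|;$
\item[(b)] the sets $hS_j,$ $h\in\Omega',$ are mutually disjoint;
\item[(c)] $\Omega S_j\subset F_j\setminus T_j$ if $R=P,$ and $\Omega S_j\subset H\setminus(F_j\cup T_j)$ if $R=1-P.$
\end{enumerate}
This can be done one point at a time. The number of points $s$ for which $\Omega s$ lies in the set required by (c) is at least $(1-o(1))|F_j|$ in the first case, and is infinite in the second. Each chosen point excludes at most $|\Omega'|^2$ points, and by (\ref{enull}) only $o(|F_j|)$ points are needed.

By (\ref{ecopy}) we may regard the $\eta_{a,h}$ as elements of $P_SLp.$ Define
$$
y_a=|\Omega|^{-1/2}\sum_{h\in\Omega}\Pi(t_h)\eta_{a,h}.
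$$
By (c), $y_a\in R(1-p)Lp.$ Since $\Pi(gt_h)\eta_{b,h}\in P_{\bar ghS}Lp,$ (b) gives
$$
y_a^*\Pi(g)y_b=\frac1{|\Omega|}\sum_{h\in\Omega\cap\bar g^{-1}\Omega}\eta_{a,\bar gh}^*\,\Pi(n(g,h))\,\eta_{b,h}.
$$
By (\ref{eapp}), this is within $\ep(1+\|\xi_a\|\|\xi_b\|)$ of $\la\xi_a,\pi(g)\xi_b\ra.$
\end{proof}

\begin{thm}\label{Tam}
Let $\Gamma$ be a countable group with a free normal subgroup $N$ such that $\Gamma/N$ is amenable. Then $C^*_r(\Gamma)$ is an MF-algebra.
\end{thm}

\begin{proof}
If $\Gamma/N$ is finite, this follows from \ref{Tinv} and \ref{NMF}. Otherwise we use the notation of \ref{Nset}.

By \ref{Lzero} and \ref{Thom}, there is an admissible degenerate cycle $d=(E_1,\pi,X)$ such that $x\oplus d\sim d'$ with $d'$ degenerate. The eigenspaces $E_+$ and $E_-$ of the symmetry $X$ are admissible $\Gamma$-modules. By \ref{Lemb}, they have equivariant embeddings
$$
\iota_+:E_+\to P(1-p)Lp\quad\text{and}\quad\iota_-:E_-\to(1-P)(1-p)Lp.
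$$
The two ranges are orthogonal to each other and to $E\subset pLp.$ So
$$
E'=E\oplus\iota_+(E_+)\oplus\iota_-(E_-)\subset Lp
$$
is invariant under $\Pi(\Gamma)$ and $P,$ and $(E',\Pi,2P-1)$ is unitarily equivalent to $x\oplus d.$

Put $J=\cK(E')\subset L_0$ and $B=C^*(\Pi(\Gamma),P,J)\subset L.$ Then $J$ is an ideal of $B,$ and $[P,\Pi(g)]\in J$ for all $g.$ Left multiplication defines a homomorphism $r:B\to\cL(E')$ which maps $J$ isomorphically onto the compact operators. In particular, an element of $B$ is determined by its image under $r$ together with its class modulo $J.$

The relation $x\oplus d\sim d'$ provides a projection $Q\in\cL(E')$ which commutes with $r(\Pi(\Gamma)).$ It also provides a path of projections from the class of $r(P)$ to the class of $Q,$ inside the relative commutant of $r(\Pi(\Gamma))$ in $\cL(E')/\cK(E').$ The ends of this path are conjugate by a unitary in the identity component of that relative commutant. Lift it to a unitary $W\in\cL(E').$ Then
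$$
W^*QW-r(P)\quad\text{and}\quad W^*r(\Pi(a))W-r(\Pi(a))\qquad(a\in C^*_r(\Gamma))
$$
are compact. Consequently there are unique elements $P'\in P+J$ and $\Pi'(a)\in\Pi(a)+J$ such that
$$
r(P')=W^*QW\quad\text{and}\quad r(\Pi'(a))=W^*r(\Pi(a))W.
$$
Now $P'$ is a projection, $\Pi'$ is a homomorphism on $C^*_r(\Gamma),$ and $P'$ commutes with its range. Indeed, each of these statements holds both after applying $r$ and modulo $J.$ Since $P'\in L_0,$ we obtain a homomorphism
$$
\psi:C^*_r(\Gamma)\to L_0,\qquad\psi(a)=P'\Pi'(a)\in P\Pi(a)+J.
$$

It remains to show that $\psi$ is injective. Using matrix entries over $\cQ,$ define a state on $L$ by
$$
f((b_j)_j)=\lim_{j\to\omega}\frac1{|F_j|}\sum_{h\in F_j}\tau(b_j(h,h)).
$$
If $\xi\in Lp,$ the trace property of $\tau$ and (\ref{enull}) give $f(\xi\xi^*)\le\|\xi\|^2\lim_j|T_j|/|F_j|=0.$ Hence $f$ vanishes on $J,$ and $f(\psi(g))=f(P\Pi(g)).$ This is zero for $g\notin N,$ and it equals $\tau(\phi(g))$ for $g\in N.$ Therefore $f\circ\psi=\tau_\Gamma,$ and $\psi$ is injective. By \ref{NMF}, separable subalgebras of $L_0$ are MF.
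\end{proof}

\begin{rem}
For $H=\Z,$ the restriction of $P\Pi P$ to $N$ is the sum of translates of $\phi$ used in Lemma 7.1 of \cite{Ln}, and $E$ sits at the two ends of the interval. Killing the class of an extension by the Universal Coefficient Theorem and divisibility, in order to obtain finite dimensional approximations, is the method of \cite{BD} and \cite{Sc1}. For $N=\{1\}$ the proof above is a variant of the one in \cite{Sc1}. The additional point for $N\ne\{1\}$ is that every module in the argument has to be kept weakly contained in $\phi,$ so that it can be placed inside the F\o lner sets or inside their complements.
\end{rem}

\section{Extensions by free groups and some consequences}

\begin{thm}\label{Tfree}
Let $\Gamma$ be a countable group with a free normal subgroup $N$ such that $\F=\Gamma/N$ is free. Then $C^*_r(\Gamma)$ is an MF-algebra.
\end{thm}

\begin{proof}
The extension splits, so $\Gamma=N\rtimes\F.$ By \ref{Tinv}, there are $\phi:N\to U(\cQ)$ and, for each element $s$ of a basis of $\F,$ a unitary $u_s\in\cQ$ with $u_s\phi(n)u_s^*=\phi(sns^{-1}).$ Since $\F$ is free, $\phi$ extends to a homomorphism $\Psi:\Gamma\to U(\cQ)$ with $\Psi(s)=u_s.$

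Represent $\cQ$ faithfully on a Hilbert space. Then $g\mapsto\Psi(g)\otimes\lambda_\F(\bar g)$ is equivalent to the representation induced from $\phi,$ and so it is tempered. It defines a homomorphism
$$
C^*_r(\Gamma)\to C^*(\Psi(\Gamma))\otimes_{\min}C^*_r(\F).
$$
This homomorphism is injective, because it pulls $\tau\otimes\tau_\F$ back to $\tau_\Gamma.$ Both tensor factors are MF, and $C^*_r(\F)$ is exact. So \ref{NMF} applies.
\end{proof}

\begin{cor}\label{Cout}
Let $1\to N\to\Gamma\to H\to1$ be an extension of countable groups, where $N$ is a non-abelian free group and $C^*_r(H)$ is MF. Suppose that the image of $H$ in $Out(N)$ is amenable or virtually free. Then $C^*_r(\Gamma)$ is MF. The assumption on the image always holds when $N=\F_2.$
\end{cor}

\begin{proof}
Let $\Gamma_1$ be the image of $\Gamma$ in $Aut(N).$ Since $N$ has trivial center, $\Gamma_1$ is an extension of $N$ by the image of $H$ in $Out(N),$ and $\Gamma$ embeds into $\Gamma_1\times H.$ By \ref{Tam}, \ref{Tfree} and \ref{NMF}, $C^*_r(\Gamma_1)$ is MF. It is exact, because exactness of groups passes to extensions (\cite{KW}). Hence $C^*_r(\Gamma)\subset C^*_r(\Gamma_1)\otimes_{\min}C^*_r(H)$ is MF. Finally, $Out(\F_2)\cong GL_2(\Z)$ is virtually free.
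\end{proof}

\begin{cor}\label{Cex}
The algebra $C^*_r(\Gamma)$ is MF in each of the following cases.

{\rm (1)} $\Gamma$ is an extension of the fundamental group of a closed orientable surface by an amenable group.

{\rm (2)} $\Gamma$ acts on a tree without inversions and has a homomorphism to an amenable group which is injective on all vertex stabilizers. This includes all Baumslag--Solitar groups.

{\rm (3)} $\Gamma$ is $Aut(\F_2)$ or the braid group on four strands.
\end{cor}

\begin{proof}
In (1), the commutator subgroup of the surface group is free and is normal in $\Gamma,$ and the quotient is amenable. In (2), the kernel of the homomorphism acts freely on the tree, so it is free. For a Baumslag--Solitar group, use the natural homomorphism to the affine group of $\Q.$ So \ref{Tam} applies in both cases.

For (3), $Aut(\F_2)$ has a subgroup of finite index of the form $\F_2\rtimes\F_2.$ The pure braid group on four strands has the form $\Z\times(\F_3\rtimes\F_2).$ Apply \ref{Tfree} and \ref{NMF}.
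\end{proof}

\begin{cor}\label{Cext}
If $\Gamma$ is a non-amenable group as in \ref{Tam}, \ref{Tfree}, \ref{Cout} or \ref{Cex}, then $Ext(C^*_r(\Gamma))$ is not a group.
\end{cor}

\begin{proof}
The argument is the one used for free groups in \cite{HT}. An embedding of $C^*_r(\Gamma)$ into $\prod_nM_{k_n}/\bigoplus_nM_{k_n},$ viewed inside the Calkin algebra, defines an extension. If its class were invertible, the embedding would have a contractive completely positive lift. Compressing the lift to the diagonal blocks would show that $C^*_r(\Gamma)$ is quasidiagonal. Then $\Gamma$ would be amenable, by Rosenberg's theorem (\cite{Ro}).
\end{proof}

\begin{rem}
Some of the groups covered here, such as the virtually special ones, were already known to have MF reduced \CA s. For those, \cite{MT} gives more, namely strongly convergent genuine representations. Our method yields only approximate representations of $\Gamma.$ It does not decide whether the MF property passes to amenable extensions of an arbitrary kernel, and it does not reach braid groups on five or more strands.
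\end{rem}

\begin{thebibliography}{GKMP}

\bibitem[Bl]{Bl} B. Blackadar, {\em $K$-theory for operator algebras}, 2nd ed., MSRI Publications 5, Cambridge University Press, 1998.

\bibitem[BK]{BK} B. Blackadar and E. Kirchberg, {\em Generalized inductive limits of finite-dimensional $C^*$-algebras}, Math. Ann. {\bf 307} (1997), 343--380.

\bibitem[BD]{BD} N. Brown and M. Dadarlat, {\em Extensions of quasidiagonal $C^*$-algebras and $K$-theory}, Adv. Stud. Pure Math. {\bf 38} (2004), 65--84.

\bibitem[CC]{CC} P.-A. Cherix, M. Cowling, P. Jolissaint, P. Julg and A. Valette, {\em Groups with the Haagerup property}, Progress in Mathematics 197, Birkh\"auser, 2001.

\bibitem[CM]{CM} B. Collins and C. Male, {\em The strong asymptotic freeness of Haar and deterministic matrices}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 47} (2014), 147--163.

\bibitem[Cu]{Cu} J. Cuntz, {\em $K$-theoretic amenability for discrete groups}, J. Reine Angew. Math. {\bf 344} (1983), 180--195.

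\bibitem[ES]{ES} G. Elek and E. Szab\'o, {\em On sofic groups}, J. Group Theory {\bf 9} (2006), 161--171.

\bibitem[GKMP]{GKMP} D. Gao, S. Kunnawalkam Elayavalli, A. Manzoor and G. Patchell, {\em A new source of purely finite matricial fields}, preprint, 2026.

\bibitem[GM]{GM} M. Gromov and V. Milman, {\em A topological application of the isoperimetric inequality}, Amer. J. Math. {\bf 105} (1983), 843--854.

\bibitem[HT]{HT} U. Haagerup and S. Thorbj\o rnsen, {\em A new application of random matrices: $Ext(C^*_{\rm red}(F_2))$ is not a group}, Ann. of Math. {\bf 162} (2005), 711--775.

\bibitem[HS]{HS} D. Hadwin and J. Shen, {\em Some examples of Blackadar and Kirchberg's MF algebras}, Internat. J. Math. {\bf 21} (2010), 1239--1266.

\bibitem[HK]{HK} N. Higson and G. Kasparov, {\em $E$-theory and $KK$-theory for groups which act properly and isometrically on Hilbert space}, Invent. Math. {\bf 144} (2001), 23--74.

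\bibitem[KW]{KW} E. Kirchberg and S. Wassermann, {\em Permanence properties of $C^*$-exact groups}, Doc. Math. {\bf 4} (1999), 513--558.

\bibitem[Ln]{Ln} H. Lin, {\em AF-embedding of crossed products of AH-algebras by $\Z$ and asymptotic AF-embedding}, arXiv preprint, December 2006.

\bibitem[LM]{LM} L. Louder and M. Magee, {\em Strongly convergent unitary representations of limit groups}, J. Funct. Anal. {\bf 288} (2025).

\bibitem[LS]{LS} A. Lubotzky and Y. Shalom, {\em Finite representations in the unitary dual and Ramanujan groups}, Contemp. Math. {\bf 347} (2004), 173--189.

\bibitem[Ma]{Ma} M. Magee, {\em Strong convergence of unitary and permutation representations of groups}, preprint, 2025.

\bibitem[MT]{MT} M. Magee and J. Thomas, {\em Strongly convergent unitary representations of right-angled Artin groups}, arXiv:2308.00863.

\bibitem[MM]{MM} E. Meckes and M. Meckes, {\em Spectral measures of powers of random matrices}, Electron. Commun. Probab. {\bf 18} (2013), no. 78.

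\bibitem[RS]{RS} T. Rainone and C. Schafhauser, {\em Crossed products of nuclear $C^*$-algebras and their traces}, Adv. Math. {\bf 347} (2019), 105--149.

\bibitem[Ro]{Ro} J. Rosenberg, appendix to D. Hadwin, {\em Strongly quasidiagonal $C^*$-algebras}, J. Operator Theory {\bf 18} (1987), 3--18.

\bibitem[Sc1]{Sc1} C. Schafhauser, {\em A new proof of the Tikuisis--White--Winter theorem}, J. Reine Angew. Math. {\bf 759} (2020), 291--304.

\bibitem[Sc2]{Sc2} C. Schafhauser, {\em Finite dimensional approximations of certain amalgamated free products of groups}, preprint, 2023.

\bibitem[Sk]{Sk} G. Skandalis, {\em Une notion de nucl\'earit\'e en $K$-th\'eorie}, $K$-Theory {\bf 1} (1988), 549--573.

\bibitem[Sz]{Sz} G. Szab\'o, {\em The uniqueness theorem for Kasparov theory}, arXiv:2601.23029.

\bibitem[TWW]{TWW} A. Tikuisis, S. White and W. Winter, {\em Quasidiagonality of nuclear $C^*$-algebras}, Ann. of Math. {\bf 185} (2017), 229--284.

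\bibitem[Tu]{Tu} J.-L. Tu, {\em La conjecture de Baum--Connes pour les feuilletages moyennables}, $K$-Theory {\bf 17} (1999), 215--264.

\end{thebibliography}
\end{document}
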